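\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\pE}{\mathbb E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[Invertibility of random submatrices at linear sparsity]{Invertibility of random submatrices at linear sparsity via a block tridiagonal representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an $n\times p$ matrix with unit columns and coherence $\mu$, and let $X_T$ consist of $s$ columns chosen uniformly at random. We prove that, for every $r>0$,
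\[
\bP\big(\|X_T^*X_T-\Id\|\ge r\big)\le 2s\left(\frac{e^2(1+r)}{r^2}\,\frac{s\|X\|^2}{p}\right)^{r/\mu}.
\]
This removes the factor $\log p$ from the sparsity condition of Cand\`es--Plan and Chr\'etien--Darses, under a weaker coherence condition. The exponent $r/\mu$ is optimal. When $\mu\log p\to0$ we also obtain the optimal constant in the sparsity condition, and we show that the extreme singular values of a random subset of a tight frame converge to the edges given by Wachter's law. The proofs represent the random Gram matrix by a deterministic block tridiagonal operator.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem statement}

Consider a real or complex $n\times p$ matrix $X$ whose columns $X_1,\dots,X_p$ are unit vectors. Write $\|X\|$ for its operator norm and
\[
\mu=\mu(X)=\max_{j\ne j'}|X_j^*X_{j'}|
\]
for its coherence. Draw $T$ uniformly among the subsets of $\{1,\dots,p\}$ with $s$ elements, and keep the corresponding columns to form $X_T$. We ask how large $s$ and $\mu$ can be if the quasi-isometry property $\|X_T^*X_T-\Id\|<r$ is to hold with high probability. This property underlies the average-case analysis of sparse recovery, and conditions in terms of $\mu$ and $\|X\|$ can be checked on a given matrix.

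The subject goes back to Bourgain and Tzafriri \cite{BT87,BT91}. From a moment bound of Tropp \cite{TrCRAS}, Cand\`es and Plan \cite{CP} deduced that $\mu\lesssim1/\log p$ and $s\lesssim p/(\|X\|^2\log p)$ suffice. Chr\'etien and Darses \cite[Theorem 3.1]{CD} obtained much better constants: for $r\in(0,1)$ and $\alpha\ge1$, the conditions
\begin{equation}\label{CD}
\mu\le\frac{r}{2(1+\alpha)\log p},\qquad s\le\frac{r^2}{4(1+\alpha)e^2}\,\frac{p}{\|X\|^2\log p}
\end{equation}
imply that the failure probability is at most $216\,p^{-\alpha}$. Their method was extended to non-uniform sampling by Ruetz and Schnass \cite{RS}, and recently to coherent dictionaries by Schnass \cite{Sch}. In terms of $\mu$ and $\|X\|$, these extensions give tail bounds of the form
\[
Cp\,\exp\left(-c\min\left\{\frac r\mu,\frac{r^2p}{s\|X\|^2}\right\}\right),
\]
so the logarithm remains in the condition on $s$. Another estimate of Tropp \cite{TrCond} requires $s\mu^2\log s$ to be small, which forces $s\lesssim n/\log n$ when $p\ge2n$.

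The random paving theorem \cite{BT91,TrPav} does allow a sampling rate $s/p$ without a logarithm, at a price. Applied to $H=X^*X-\Id$, it requires $\mu\le\|H\|(\log p)^{-1-\varepsilon}$ for a fixed $\varepsilon>0$, and the rate is $(0.01\,r/\|H\|)^{2+2/\varepsilon}$. This is far below $r^2/\|X\|^2$ when $\|X\|$ is large.

A second line of work concerns tight frames with $s$, $n$ and $p$ proportional. Haikin, Zamir and Gavish \cite{HZG} conjectured that, for equiangular and similar frames, the spectrum of $X_T^*X_T$ follows Wachter's MANOVA law. For the empirical spectral distribution, this was proved in a special case by Magsino, Mixon and Parshall \cite{MMP}, and for $\mu\le p^{-1/2+o(1)}$ by Kunisky \cite{Kun}. The convergence of the extreme eigenvalues, which is what invertibility requires, is listed among the open problems of \cite{Kun}.

\subsection{Our contribution}

We show that the logarithm in the second condition of \eqref{CD} is unnecessary, and that the constant in the first can be taken arbitrarily large. Both facts follow from one tail bound, Theorem \ref{main}, whose exponent and whose threshold in $s$ are best possible. Theorem \ref{edge} treats the two extreme singular values separately. It shows that, when $\mu\log p\to0$, most submatrices are well conditioned up to $s=(1-\varepsilon)p/\|X\|^2$. For a tight frame this means $s=(1-\varepsilon)n$. Corollary \ref{tight} deduces the convergence of the extreme eigenvalues for tight frames.

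The proofs use neither decoupling nor a matrix Chernoff inequality. We let the random matrix act by multiplication on vector-valued polynomials in the selectors, and we study this deterministic operator degree by degree. That general strategy is not ours. Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW} develop it for Gaussian series, and Heidary \cite{Hei} uses it for sparse embeddings. The new ingredient is Proposition \ref{rep}: for a random principal submatrix the operator is block tridiagonal, and its blocks in degree $m$ are controlled by $s\|X\|^2/p$ and by the Gram matrices of only $m+1$ columns.

\subsection{Additional notations}

To avoid trivial cases, we assume $\mu>0$ and $1\le s<p$. We set $[p]=\{1,\dots,p\}$ and
\[
H=X^*X-\Id,\qquad \delta=\frac sp,\qquad \sigma=\sqrt{\frac sp}\,\|X\|.
\]
The submatrix of $M$ with rows in $S$ and columns in $S'$ is $M_{S,S'}$, and $\|M\|_{1\to2}$ is the largest Euclidean norm of a column of $M$. The restricted isometry constants are
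\[
\theta_k=\max_{|S|\le k}\|H_{S,S}\|.
\]
By Gershgorin's theorem, $\theta_{m+1}\le m\mu$ for all $m\ge0$.

The selectors $\delta_1,\dots,\delta_p$ are independent $0$--$1$ variables, with mean $\delta$ unless stated otherwise. We put $\Omega=\{j:\delta_j=1\}$ and $R=\diag(\delta_1,\dots,\delta_p)$.

\section{Preliminary results}

\subsection{Poissonization}

The following comparison is standard; see \cite{CP,TrPav}.

\begin{lemm}\label{poisson}
For every interval $I\subset\R$,
\[
\bP(H_{T,T}\text{ has an eigenvalue outside }I)\le2\,\bP(H_{\Omega,\Omega}\text{ has an eigenvalue outside }I).
\]
\end{lemm}

\begin{proof}
By Cauchy interlacing, the property of having an eigenvalue outside $I$ passes from an index set to its supersets. Given $|\Omega|=l\ge s$, a uniform $s$-subset of $\Omega$ has the law of $T$. Finally, $\bP(|\Omega|\ge s)\ge1/2$, because a binomial law with integer mean $s$ has median $s$ \cite{JS}.
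\end{proof}

\subsection{On block tridiagonal operators}

Let $\cK=\bigoplus_{m\ge0}\cK_m$ be an orthogonal decomposition of a finite-dimensional Hilbert space, with $\cK_m=\{0\}$ for large $m$. Let $P_m$ be the orthogonal projection onto $\cK_m$. An operator $A$ on $\cK$ is \emph{block tridiagonal} if $P_lAP_m=0$ whenever $|l-m|\ge2$.

The next lemma is a decay estimate of Combes--Thomas type \cite{CT}. Its first step is the argument behind the Davis--Kahan theorem \cite{DK}.

\begin{lemm}\label{decay}
Let $A$ be self-adjoint and block tridiagonal. Suppose that
\[
\|P_mAP_m\|\le b_m,\qquad\|P_{m+1}AP_m\|\le a_m\qquad(0\le m\le k),
\]
where $0<a_0\le\dots\le a_k$ and $b_0\le\dots\le b_k$. Let $r\ge b_k+2a_k$, and let $\Pi$ be the spectral projection of $A$ associated with $\{x:|x|\ge r\}$. Then
\[
\|\Pi P_0\|\le\exp\Big(-\sum_{m=0}^k\phi_m\Big),\qquad\text{where}\quad\phi_m=\arcosh\frac{r-b_m}{2a_m}.
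\]
\end{lemm}

\begin{proof}
Set $y_m=\|P_m\Pi\|$ and $a_{-1}=y_{-1}=0$. Let $B$ be the inverse of $A$ on the range of $\Pi$, extended by zero on the kernel of $\Pi$. Then $\Pi=A\Pi B$ and $\|B\|\le1/r$. Hence, for $0\le m\le k$,
\[
r\,y_m\le\|P_mA\Pi\|\le a_{m-1}y_{m-1}+b_my_m+a_my_{m+1},
\]
that is,
\begin{equation}\label{rec}
a_m\big(e^{\phi_m}+e^{-\phi_m}\big)y_m\le a_{m-1}y_{m-1}+a_my_{m+1}.
\end{equation}
We claim that $y_m\le e^{-\phi_m}y_{m+1}$ for $0\le m\le k$. For $m=0$ this follows from \eqref{rec}. Suppose that it holds for $m-1$. Since $a_{m-1}\le a_m$ and $\phi_{m-1}\ge\phi_m$, we get $a_{m-1}y_{m-1}\le a_me^{-\phi_m}y_m$, and \eqref{rec} gives the claim for $m$. To conclude, chain these inequalities and use $y_{k+1}\le1$.
\end{proof}

\section{Main results}

\subsection{Singular-value concentration theorems}

\begin{theo}\label{main}
For every $r>0$,
\begin{equation}\label{simple}
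\bP\big(\|X_T^*X_T-\Id\|\ge r\big)\le2s\left(\frac{e^2(1+r)\,\sigma^2}{r^2}\right)^{r/\mu}.
\end{equation}
More precisely, if $\sigma<\sqrt{1+r}-1$, then
\begin{equation}\label{precise}
\bP\big(\|X_T^*X_T-\Id\|\ge r\big)\le2s\,\exp\left(-\frac{\Lambda(r,\sigma)}{\mu}\right),
\end{equation}
where
\[
\Lambda(r,\sigma)=2\int_0^{t_*}\arcosh\left(\frac{r-\sigma^2-t}{2\sigma\sqrt{1+t}}\right)dt>0,\qquad t_*=\big(\sqrt{1+r}-\sigma\big)^2-1.
\]
\end{theo}

In the format of \eqref{CD}, this reads as follows.

\begin{coro}\label{format}
Let $r\in(0,1)$ and $\alpha,\beta>0$. If
\begin{equation}\label{new}
\mu\le\frac{\beta\,r}{(1+\alpha)\log p},\qquad s\le\frac{r^2}{e^{2+\beta}(1+r)}\,\frac{p}{\|X\|^2},
\end{equation}
then $\bP\big(\|X_T^*X_T-\Id\|\ge r\big)\le p^{-\alpha}$.
\end{coro}

\begin{proof}
The right-hand side of \eqref{simple} is at most $2se^{-\beta r/\mu}\le2s\,p^{-1-\alpha}$. Moreover $2s\le p$, by \eqref{new} and $\|X\|\ge1$.
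\end{proof}

Our second theorem locates each end of the spectrum. It needs only the restricted isometry property of order about $\log s$. Define the angles
\[
\omega=\arcsin\sqrt\delta,\qquad\psi(u)=\arcsin\min\{1,\sqrt u/\|X\|\},
\]
and, for $\theta\in[0,1]$,
\begin{align*}
\lambda_+(\theta)&=\|X\|^2\sin^2\big(\min\{\psi(1+\theta)+\omega,\ \pi/2\}\big),\\
\lambda_-(\theta)&=\|X\|^2\sin^2\big(\max\{\psi(1-\theta)-\omega,\ 0\}\big).
\end{align*}
Then $\lambda_-(\theta)<\lambda_+(\theta)$, and subadditivity of the sine gives
\begin{equation}\label{MP}
\sqrt{1-\theta}-\sigma\le\sqrt{\lambda_-(\theta)},\qquad\sqrt{\lambda_+(\theta)}\le\sqrt{1+\theta}+\sigma.
\end{equation}

\begin{theo}\label{edge}
Let $k\ge1$ be an integer, let $\theta_{k+1}\le\theta\le1$ and $\eta\in(0,1]$, and put $\Delta=\lambda_+(\theta)-\lambda_-(\theta)$. With probability at least $1-8s\,e^{-3k\sqrt\eta}$, all the eigenvalues of $X_T^*X_T$ lie in
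\[
\big[\lambda_-(\theta)-\eta\Delta,\ \lambda_+(\theta)+\eta\Delta\big].
\]
\end{theo}

Suppose that $\mu\log(2s)\to0$ and that $\sigma$ stays bounded. The choice
\begin{equation}\label{choice}
k=\Big\lceil\sqrt{\log(2s)/\mu}\,\Big\rceil,\qquad\theta=k\mu
\end{equation}
gives $\theta\to0$ and $k/\log(2s)\to\infty$. By \eqref{MP}, the singular values of $X_T$ then lie in $[1-\sigma-o(1),\,1+\sigma+o(1)]$ with probability tending to one.

Recall that $X$ is a tight frame if $XX^*=(p/n)\Id$. In that case Theorem \ref{edge} is asymptotically exact.

\begin{coro}\label{tight}
Consider a sequence of tight frames with unit columns such that $p\to\infty$, $n/p\to\gamma\in(0,1)$, $s/p\to\rho\in(0,1)$ and $\mu\log p\to0$. Then, in probability,
\begin{align*}
\lambda_{\max}(X_T^*X_T)&\longrightarrow\Big(\sqrt{1-\rho}+\sqrt{\rho(1-\gamma)/\gamma}\Big)^2&&\text{if }\rho\le1-\gamma,\\
\lambda_{\min}(X_T^*X_T)&\longrightarrow\Big(\sqrt{1-\rho}-\sqrt{\rho(1-\gamma)/\gamma}\Big)^2&&\text{if }\rho\le\gamma.
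\end{align*}
\end{coro}

In the remaining cases, a dimension count shows that eventually $\lambda_{\max}=p/n$, respectively $\lambda_{\min}=0$. Equiangular tight frames, such as the Paley frames, satisfy $\mu\le n^{-1/2}$. Frames made of a random proportion of the rows of the Fourier matrix satisfy $\mu=O(\sqrt{(\log p)/p})$ with high probability. For both families, Corollary \ref{tight} therefore answers the questions in \cite{Kun} on the limits of the extreme eigenvalues.

\subsection{Remarks on the constants and their optimality}

For $\beta=1$, the conditions \eqref{new} are weaker than \eqref{CD} for all $p\ge2$, $\alpha\ge1$ and $r\in(0,1)$, because $e(1+r)<8\log2$. Under \eqref{CD} itself, \eqref{simple} replaces $216\,p^{-\alpha}$ by the superpolynomially small quantity $2s\,p^{-2(1+\alpha)\log(4\log p)}$.

For the benchmark $r=1/2$, $\alpha=2\log2$ used in \cite{CD}, the admissible values are approximately as follows. The first two rows are taken from \cite{CD}.
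\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lcc}
\hline
 & $\mu\log p$ & $s\|X\|^2/p$\\
\hline
Cand\`es--Plan & $0.0017$ & $0.00012/\log p$\\
Chr\'etien--Darses & $0.1$ & $0.0035/\log p$\\
Corollary \ref{format}, $\beta=1/2$ & $0.1$ & $0.013$\\
Corollary \ref{format}, $\beta=1$ & $0.2$ & $0.008$\\
Inequality \eqref{precise} & $o(1)$ & $0.05$\\
\hline
\end{tabular}
\end{center}

The next result limits any further improvement.

\begin{prop}\label{optimal}
Let $r\in(0,1)$.
\begin{enumerate}
\item[(i)] Let $m\ge1$ be an integer, let $p$ be a multiple of $m+1$, and let $2m\le s<p$. There is a real $p\times p$ matrix $X$ with unit columns and $\mu=r/m$ such that
\[
\bP\big(\|X_T^*X_T-\Id\|\ge r\big)\ge\frac{M}{1+M},\qquad M=s\left(\frac{\sigma^2}{8}\right)^{r/\mu}.
\]
\item[(ii)] For every $\sigma_0>\sqrt{1+r}-1$, there is a sequence of real matrices with unit columns and of sample sizes, with $p\to\infty$, $\sigma\to\sigma_0$ and $\mu=O(\sqrt{(\log p)/p})$, such that $\bP\big(\|X_T^*X_T-\Id\|\ge r\big)\to1$.
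\end{enumerate}
\end{prop}

By (ii), the range of $\sigma$ in \eqref{precise} cannot be enlarged. By (i), the exponent in \eqref{simple} is exact. Indeed, fix $r,\varepsilon\in(0,1)$, and let $s\to\infty$ and $\sigma\to0$. The failure probability tends to $0$ for all matrices with
\[
\mu\log s\le(1-\varepsilon)\,r\log(1/\sigma^2),
\]
whereas it tends to $1$ for the matrices in (i) if $\mu\log s\ge(1+\varepsilon)\,r\log(1/\sigma^2)$. We do not claim that the rate $\Lambda(r,\sigma)$ is optimal for intermediate values of $\sigma$.

\section{Proof of Theorems \ref{main} and \ref{edge}}

We rely on two propositions, which are proved in Section \ref{secrep}. The first holds for unequal selection probabilities and does not require $H$ to come from a Gram matrix.

\begin{prop}\label{rep}
Let $H$ be a Hermitian $p\times p$ matrix with zero diagonal. Let the selectors be independent with $\pE\,\delta_j=q_j\in(0,1)$, and set
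\[
W=\diag(\sqrt{q_1},\dots,\sqrt{q_p}),\qquad\kappa_k=\max_{|S|\le k}\|(WH)_{S^c,S}\|.
\]
There are a self-adjoint block tridiagonal operator $A$ on a finite-dimensional space $\cK=\bigoplus_{m\ge0}\cK_m$ and an orthonormal basis $e_1,\dots,e_p$ of $\cK_0$ such that
\begin{equation}\label{trace}
\pE\,\tr\varphi(H_{\Omega,\Omega})=\sum_{j=1}^pq_j\,\langle e_j,\varphi(A)e_j\rangle
\end{equation}
for every function $\varphi:\R\to\R$, and such that, for every $m\ge0$,
\begin{equation}\label{blocks}
\|P_mAP_m\|\le\|WHW\|+\theta_{m+1},\qquad\|P_{m+1}AP_m\|\le\kappa_{m+1}.
\end{equation}
\end{prop}

\begin{prop}\label{range}
Suppose that $H=X^*X-\Id$ and $q_j=\delta$ for all $j$, and let $A$ be the operator constructed in the proof of Proposition \ref{rep}. If $\theta_{k+1}\le\theta\le1$, then every unit vector $g\in\cK_0\oplus\dots\oplus\cK_k$ satisfies
\[
\lambda_-(\theta)\le1+\langle g,Ag\rangle\le\lambda_+(\theta).
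\]
\end{prop}

Take for $\varphi$ in \eqref{trace} the indicator function of $\{|x|\ge r\}$. The left-hand side is then at least $\bP(\|H_{\Omega,\Omega}\|\ge r)$, and the right-hand side is $\sum_jq_j\|\Pi e_j\|^2$. Lemma \ref{decay} therefore gives
\begin{equation}\label{master}
\bP\big(\|H_{\Omega,\Omega}\|\ge r\big)\le\Big(\sum_{j=1}^pq_j\Big)\exp\Big(-2\sum_{m=0}^k\arcosh\frac{r-b_m}{2a_m}\Big)
\end{equation}
for all nondecreasing sequences $a_m\ge\kappa_{m+1}$ and $b_m\ge\|WHW\|+\theta_{m+1}$ with $a_0>0$ and $b_k+2a_k\le r$.

\subsection{Proof of Theorem \ref{main}}

Here $W=\sqrt\delta\,\Id$, so $\|XW\|=\sigma$ and $\sum_jq_j=s$. The matrix $WHW$ is the difference of the positive semidefinite matrices $(XW)^*(XW)$ and $W^2$. Both have norm at most $\sigma^2$, since the second is the diagonal of the first. Thus $\|WHW\|\le\sigma^2$. Next, the identity matrix does not contribute to the block $S^c\times S$, so
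\[
\|(WH)_{S^c,S}\|=\|((XW)_{S^c})^*X_S\|\le\sigma\sqrt{1+\theta_{|S|}}.
\]
We may therefore use \eqref{master} with
\[
a_m=\sigma\sqrt{1+m\mu},\qquad b_m=\sigma^2+m\mu.
\]

Assume that $\sigma<\sqrt{1+r}-1$. Then $t_*>0$ and $\sqrt{1+t_*}+\sigma=\sqrt{1+r}$, so that $r-\sigma^2=t_*+2\sigma\sqrt{1+t_*}$. For $0\le t\le t_*$ we obtain
\begin{equation}\label{ratio}
c(t):=\frac{r-\sigma^2-t}{2\sigma\sqrt{1+t}}=\sqrt{\frac{1+t_*}{1+t}}+\frac{t_*-t}{2\sigma\sqrt{1+t}}.
\end{equation}
This function decreases strictly to $c(t_*)=1$. Hence $\Lambda(r,\sigma)>0$, the integer $k=\lfloor t_*/\mu\rfloor$ is admissible in \eqref{master}, and
\[
2\sum_{m=0}^k\arcosh c(m\mu)\ge\frac2\mu\int_0^{t_*}\arcosh c(t)\,dt=\frac{\Lambda(r,\sigma)}{\mu}.
\]
Lemma \ref{poisson} with $I=(-r,r)$ now yields \eqref{precise}.

To deduce \eqref{simple}, we use an elementary estimate. For $r>2a>0$ and $\phi=\log(r/a)$, Fubini's theorem gives
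\begin{equation}\label{young}
\begin{split}
\int_{2a}^r\arcosh\frac{x}{2a}\,dx&=\int_0^\infty(r-2a\cosh u)_+\,du\\
&\ge\int_0^\phi(r-2a\cosh u)\,du\ \ge\ r\phi-ae^\phi\ =\ r\log\frac{r}{ea}.
\end{split}
\end{equation}
Set $a=\sigma\sqrt{1+r}$. If $r\le ea$, the right-hand side of \eqref{simple} exceeds $1$ and there is nothing to prove. Otherwise $r>2a$, so
\[
\sigma<\frac{r}{2\sqrt{1+r}}\le\frac{r}{1+\sqrt{1+r}}=\sqrt{1+r}-1,
\]
and \eqref{precise} applies. By \eqref{ratio} and $t_*\le r$, we have $c(t)\ge(2a+t_*-t)/(2a)$. Moreover $2a+t_*=r+\sigma^2\ge r$. Substituting $x=2a+t_*-t$ and using \eqref{young}, we find
\[
\Lambda(r,\sigma)\ge2\int_{2a}^r\arcosh\frac{x}{2a}\,dx\ge r\log\frac{r^2}{e^2(1+r)\sigma^2}.
\]
This proves \eqref{simple}.\qed

\subsection{Proof of Theorem \ref{edge}}

We use Chebyshev polynomials as in the classical analysis of the Lanczos method. Write $\lambda_\pm=\lambda_\pm(\theta)$, let $C_k$ be the Chebyshev polynomial of the first kind of degree $k$, and put
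\[
Q(x)=C_k\left(\frac{2(1+x)-\lambda_+-\lambda_-}{\Delta}\right).
\]
Let $A_k$ be the compression of $A$ to $\cK_0\oplus\dots\oplus\cK_k$. By Proposition \ref{range}, the spectrum of $\Id+A_k$ lies in $[\lambda_-,\lambda_+]$, so $\|Q(A_k)\|\le1$. Since $A$ is block tridiagonal, $A^le_j\in\cK_0\oplus\dots\oplus\cK_l$, and therefore $A^le_j=A_k^le_j$ for $l\le k$. By \eqref{trace},
\[
\pE\,\tr Q(H_{\Omega,\Omega})^2=\delta\sum_{j=1}^p\|Q(A)e_j\|^2=\delta\sum_{j=1}^p\|Q(A_k)e_j\|^2\le s.
\]
On the other hand, if $1+x\notin[\lambda_--\eta\Delta,\lambda_++\eta\Delta]$, then
\[
Q(x)^2\ge C_k(1+2\eta)^2=\cosh^2\big(2k\arsinh\sqrt\eta\big)\ge\tfrac14e^{3k\sqrt\eta},
\]
because $\arsinh y\ge3y/4$ on $[0,1]$. By Markov's inequality, $H_{\Omega,\Omega}$ has such an eigenvalue $x$ with probability at most $4se^{-3k\sqrt\eta}$. Lemma \ref{poisson} finishes the proof.\qed

\begin{rema}[Non-uniform sampling]
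Let the $q_j\in(0,1)$ be arbitrary, and set $s=\sum_jq_j$ and $\sigma=\|XW\|$. The proof of Theorem \ref{main} gives \eqref{simple} and \eqref{precise} for $X_\Omega$, without the factor $2$.

Inequality \eqref{master} also contains the bound of \cite{RS} for Hermitian matrices and independent selectors. Let $r\ge2e^2\|WHW\|$, $v=\|WH\|_{1\to2}$ and $L=\min\{r^2/(4e^2v^2),\,r/(2\mu)\}$. Take $a_m=v\sqrt{m+1}$ and $b_m=\|WHW\|+m\mu$. For $m+1\le L$ we have $(r-b_m)/(2a_m)\ge\sinh1>\cosh\frac12$. Hence $\bP(\|H_{\Omega,\Omega}\|\ge r)\le s\,e^{1-L}$, where \cite{RS} has a constant times $p\,e^{-L}$.
\end{rema}

\begin{rema}[Random paving]
Let $H$ be Hermitian with zero diagonal, $\|H\|\le1$ and entries bounded by $\mu$. With $a_m=\sqrt\delta$ and $b_m=\delta+m\mu$, the same computation from \eqref{master} and \eqref{young} gives
\[
\bP\big(\|H_{\Omega,\Omega}\|\ge\delta+r\big)\le\delta p\,\big(e^2\delta/r^2\big)^{r/\mu}.
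\]
If $\mu\le C/\log p$ and $\delta\le r^2e^{-2-2C/r}$, this is at most $\delta/p$. Random paving thus extends to entries of size $C/\log p$, with a number of blocks depending only on $C$ and $r$. This is consistent with the example of \cite{BT91} discussed in \cite{TrPav}, in which $C=2\log(1/\delta)$ grows with the number of blocks.
\end{rema}

\section{Proof of the tridiagonal representation and the range estimate}\label{secrep}

\subsection{Proof of Proposition \ref{rep}}

Let $\cF$ be the space of $\C^p$-valued functions of $(\delta_1,\dots,\delta_p)$, with inner product $\langle f,f'\rangle=\pE\,f^*f'$. Set
\[
\chi_j=\frac{\delta_j-q_j}{\sqrt{q_j(1-q_j)}},\qquad\chi_S=\prod_{j\in S}\chi_j\qquad(S\subset[p]).
\]
The $\chi_S$ form an orthonormal basis of the scalar functions. Every $f\in\cF$ therefore has an expansion $f=\sum_S\chi_Sf_S$ with $f_S\in\C^p$, and $\|f\|^2=\sum_S\|f_S\|_2^2$. We call $f$ \emph{homogeneous of degree $m$} if $f_S=0$ for $|S|\ne m$.

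Matrices, deterministic or random, act on $\cF$ by pointwise multiplication. A deterministic matrix acts on each coefficient $f_S$ separately. The selector matrix $R$ acts as an orthogonal projection.

\smallskip
\emph{Construction of $A$.} Let $e_1,\dots,e_p$ be the canonical basis of $\C^p$, also viewed as constant functions. Define
\[
\cK_m=\operatorname{span}\{\chi_Se_j:\ |S|=m,\ j\notin S\},\qquad\cK=\bigoplus_{m\ge0}\cK_m\subset\cF.
\]
Let $U:\cK\to\cF$ be the isometry given by $U(\chi_Se_j)=\chi_{S\cup\{j\}}e_j$. The basic observation is that, for $g\in\cK$ and every $S$,
\begin{equation}\label{support}
g_S\text{ is supported in }S^c,\qquad(Ug)_S\text{ is supported in }S.
\end{equation}
With $V=\diag(\sqrt{1-q_1},\dots,\sqrt{1-q_p})$, define $J:\cK\to\cF$ by
\[
Jg=Wg+VUg.
\]
For $j\notin S$,
\[
J(\chi_Se_j)=\big(\sqrt{q_j}+\sqrt{1-q_j}\,\chi_j\big)\chi_Se_j=\frac{\delta_j}{\sqrt{q_j}}\,\chi_Se_j.
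\]
These vectors are orthonormal, by independence. They span the range of $R$, because the $j$th coordinate of an element of that range is $\delta_j$ times a function of the other selectors. Thus $J$ is a unitary map from $\cK$ onto the range of $R$. We set
\[
A=J^*HJ.
\]

\smallskip
\emph{The trace formula.} Since $JJ^*=R$ and $RJ=J$, we have $JA=(RHR)J$. It follows that $\varphi(A)=J^*\varphi(RHR)J$, first for polynomials and then for all $\varphi$, the spectra being finite. As $Je_j=\delta_je_j/\sqrt{q_j}$,
\[
\sum_jq_j\langle e_j,\varphi(A)e_j\rangle=\pE\sum_{j\in\Omega}\big(\varphi(RHR)\big)_{jj}=\pE\,\tr\varphi(H_{\Omega,\Omega}),
\]
where the trace is $0$ if $\Omega$ is empty. This is \eqref{trace}.

\smallskip
\emph{The blocks.} Let $g\in\cK_m$ and $h=Ug$. The functions $Wg$ and $Vh$ are homogeneous of degrees $m$ and $m+1$, and $H$ preserves homogeneity. For $g'\in\cK_l$, the quantity $\langle g',Ag\rangle=\langle Jg',HJg\rangle$ therefore vanishes when $|l-m|\ge2$. So $A$ is block tridiagonal.

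On the diagonal,
\[
\langle g,Ag\rangle=\sum_{|S|=m}g_S^*\,WHW\,g_S+\sum_{|S|=m+1}(Vh_S)^*H(Vh_S).
\]
The first sum has modulus at most $\|WHW\|\,\|g\|^2$. By \eqref{support}, the term indexed by $S$ in the second sum involves only $H_{S,S}$. Since $\|V\|\le1$, that sum has modulus at most $\theta_{m+1}\|h\|^2=\theta_{m+1}\|g\|^2$. As $P_mAP_m$ is self-adjoint, the first bound in \eqref{blocks} follows.

Finally, for $g'\in\cK_{m+1}$, only the degree $m+1$ contributes:
\[
\langle g',Ag\rangle=\sum_{|S|=m+1}(g'_S)^*\,WH\,(Vh_S).
\]
By \eqref{support}, the term indexed by $S$ involves only $(WH)_{S^c,S}$. The Cauchy--Schwarz inequality gives
\[
|\langle g',Ag\rangle|\le\kappa_{m+1}\sum_S\|g'_S\|_2\|h_S\|_2\le\kappa_{m+1}\|g'\|\,\|g\|,
\]
which is the second bound in \eqref{blocks}.\qed

\subsection{Proof of Proposition \ref{range}}

Set $h=Ug$ and $f=Jg=\sqrt\delta\,g+\sqrt{1-\delta}\,h$. Both are unit vectors, and $g\perp h$ by \eqref{support}. Writing $\|Xf\|^2=\pE\|Xf\|_2^2$, we get
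\[
1+\langle g,Ag\rangle=\|Xf\|^2,\qquad\langle f,h\rangle=\sqrt{1-\delta}=\cos\omega.
\]
Each nonzero coefficient $h_S$ is supported in a set of size at most $k+1$, so
\begin{equation}\label{Xh}
1-\theta\le\|Xh\|^2=\sum_S\|Xh_S\|_2^2\le1+\theta.
\end{equation}
Let $G=X^*X/\|X\|^2$, so that $0\preceq G\preceq\Id$. To a unit vector $u\in\cF$ we attach the angle $\Psi(u)\in[0,\pi/2]$ defined by
\[
\sin\Psi(u)=\|G^{1/2}u\|=\frac{\|Xu\|}{\|X\|},\qquad\cos\Psi(u)=\|(\Id-G)^{1/2}u\|.
\]
By the Cauchy--Schwarz inequality,
\begin{align*}
\cos\omega&=\langle f,Gh\rangle+\langle f,(\Id-G)h\rangle\\
&\le\sin\Psi(f)\sin\Psi(h)+\cos\Psi(f)\cos\Psi(h)=\cos\big(\Psi(f)-\Psi(h)\big).
\end{align*}
Thus $|\Psi(f)-\Psi(h)|\le\omega$. By \eqref{Xh}, $\psi(1-\theta)\le\Psi(h)\le\psi(1+\theta)$. Since $\|Xf\|^2=\|X\|^2\sin^2\Psi(f)$, the proposition follows.\qed

\section{Proof of the optimality results}

\subsection{Proof of Corollary \ref{tight}}

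Let
\[
z_\pm=\big(\sqrt{\gamma(1-\rho)}\pm\sqrt{\rho(1-\gamma)}\big)^2.
\]
The claimed limits are $z_\pm/\gamma$. We have $\|X\|^2=p/n\to1/\gamma$. With the choice \eqref{choice}, it follows that $\lambda_+(\theta)\to z_+/\gamma$ if $\rho\le1-\gamma$, and that $\lambda_-(\theta)\to z_-/\gamma$ if $\rho\le\gamma$. Theorem \ref{edge}, with $\eta$ fixed and arbitrarily small, then gives the upper bound on $\lambda_{\max}$ and the lower bound on $\lambda_{\min}$.

Let $B=(n/p)X^*X$, an orthogonal projection. It remains to show that any fixed open subinterval of $(z_-,z_+)$ contains an eigenvalue of $B_{T,T}$ with probability tending to one.

We use the following criterion of Kunisky \cite[Theorem 1.5]{Kun}. Let $R$ and $B$ be random $p\times p$ orthogonal projections with $p^{-1}\pE\tr R\to\rho$ and $p^{-1}\pE\tr B\to\gamma$, where $\rho,\gamma\in(0,1)$. Suppose that
\begin{equation}\label{free}
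\frac1p\,\pE\,\tr\big[\big((R-\rho\,\Id)(B-\gamma\,\Id)\big)^l\big]\longrightarrow0\qquad\text{for every }l\ge1.
\end{equation}
Then the expected moments of the empirical spectral distribution of $RBR$ converge to those of Wachter's law $\nu$. This is a probability measure on $[0,1]$ with a positive density on $(z_-,z_+)$.

In our case $B-(n/p)\Id=(n/p)H$ and $R-\delta\,\Id=\sqrt{\delta(1-\delta)}\,\Xi$, where $\Xi=\diag(\chi_1,\dots,\chi_p)$. The norms of $H$ and $\Xi$ on $\cF$ stay bounded. So \eqref{free} will follow if $\langle e_j,(H\Xi)^le_j\rangle\to0$ uniformly in $j$.

Note that $\Xi$ coincides with $U$ on $\cK$. Let $P$ be the orthogonal projection of $\cF$ onto $\cK$; it restricts each coefficient $f_S$ to $S^c$. Define $v_0=e_j$ and $v_{m+1}=PHUv_m\in\cK_{m+1}$. By \eqref{support}, the coefficients of $H\Xi v_m-v_{m+1}=(\Id-P)HUv_m$ are the vectors $H_{S,S}(Uv_m)_S$ with $|S|=m+1$. Hence
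\[
\|H\Xi v_m-v_{m+1}\|\le m\mu\,\|v_m\|\le m\mu\,\|H\|^m.
\]
By induction, $\|(H\Xi)^le_j-v_l\|=O(\mu)$ for fixed $l$, uniformly in $j$. Since $v_l\perp e_j$ for $l\ge1$, this proves \eqref{free}.

Now let $\varphi\ge0$ be smooth, not identically zero, and supported in the given subinterval. Put $F(S)=p^{-1}\tr\varphi(B_{S,S})$. All spectra lie in $[0,1]$ and $\varphi(0)=0$, so the criterion gives $\pE F(\Omega)\to\int\varphi\,d\nu>0$. By interlacing, adding one index to $S$ changes $F(S)$ by $O(1/p)$. The Efron--Stein inequality then gives $\operatorname{Var}F(\Omega)=O(1/p)$. Finally, $T$ and $\Omega$ can be coupled so that one contains the other, and then $\pE|T\triangle\Omega|\le\sqrt p$. Thus $F(T)\to\int\varphi\,d\nu>0$ in probability, as required.\qed

\subsection{Proof of Proposition \ref{optimal}}

(i) We use a block construction, in the spirit of the counterexample to random paving in \cite{BT91}. Split $[p]$ into blocks of size $m+1$. Consider the matrix with ones on the diagonal, entries $r/m$ between distinct indices of the same block, and zeros elsewhere. Its eigenvalues are $1+r$ and $1-r/m>0$. Let $X$ be its positive square root. Then $X$ has unit columns, $\mu=r/m$ and $\sigma^2=(1+r)\delta\le2\delta$.

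Let $Z$ be the number of blocks contained in $T$. If $Z\ge1$, then $\|X_T^*X_T-\Id\|\ge r$. Since $s\ge2m$, a given block lies in $T$ with probability
\[
w=\prod_{i=0}^m\frac{s-i}{p-i}\ge\delta\,(\delta/2)^m.
\]
Using $m+1\le2^m$, we get $\pE Z=pw/(m+1)\ge s(\delta/4)^m\ge M$. The ratio $(s-i)_+/(p-i)$ is nonincreasing in $i$, so two given blocks both lie in $T$ with probability at most $w^2$. Therefore $\pE Z^2\le\pE Z+(\pE Z)^2$, and
\[
\bP(Z\ge1)\ge\frac{(\pE Z)^2}{\pE Z^2}\ge\frac{\pE Z}{1+\pE Z}\ge\frac{M}{1+M}.
\]

(ii) Fix an integer $N\ge2$, and set $\gamma=1/N$ and $\rho=\sigma_0^2/N$. For $N$ large enough, we have $\rho\le1-\gamma$ and
\[
\sqrt{1-\rho}+\sqrt{\rho(1-\gamma)/\gamma}=\sqrt{1-\sigma_0^2/N}+\sigma_0\sqrt{1-1/N}>\sqrt{1+r}.
\]
Concatenate $N$ independent Haar-distributed orthogonal $n\times n$ matrices. The result is a tight frame with unit columns and $p=Nn$. By concentration on the sphere and a union bound, its coherence is $O(\sqrt{(\log p)/p})$ with probability tending to one. Fix such a realization $X$ for each large $n$, and take $s=\lfloor\rho p\rfloor$. Then $\sigma\to\sigma_0$, and by Corollary \ref{tight}, $\lambda_{\max}(X_T^*X_T)$ converges in probability to a limit greater than $1+r$.\qed

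\begin{thebibliography}{99}

\bibitem{BKNPW} A.~S. Bandeira, D. Kunisky, P. Nizi\'c-Nikolac, L. Pesenti and R. Wang, \emph{Matrix concentration and equivalent operators on Fock spaces}, arXiv:2610.01982 (2026).

\bibitem{BT87} J. Bourgain and L. Tzafriri, \emph{Invertibility of ``large'' submatrices with applications to the geometry of Banach spaces and harmonic analysis}, Israel J. Math. \textbf{57} (1987), 137--224.

\bibitem{BT91} J. Bourgain and L. Tzafriri, \emph{On a problem of Kadison and Singer}, J. Reine Angew. Math. \textbf{420} (1991), 1--43.

\bibitem{CP} E.~J. Cand\`es and Y. Plan, \emph{Near-ideal model selection by $\ell_1$ minimization}, Ann. Statist. \textbf{37} (2009), 2145--2177.

\bibitem{CD} S. Chr\'etien and S. Darses, \emph{Invertibility of random submatrices via tail-decoupling and a matrix Chernoff inequality}, Statist. Probab. Lett. \textbf{82} (2012), 1479--1487.

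\bibitem{CT} J.-M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. \textbf{34} (1973), 251--270.

\bibitem{DK} C. Davis and W.~M. Kahan, \emph{The rotation of eigenvectors by a perturbation. III}, SIAM J. Numer. Anal. \textbf{7} (1970), 1--46.

\bibitem{HZG} M. Haikin, R. Zamir and M. Gavish, \emph{Random subsets of structured deterministic frames have MANOVA spectra}, Proc. Natl. Acad. Sci. USA \textbf{114} (2017), E5024--E5033.

\bibitem{Hei} D. Heidary, \emph{SparseStack is an optimal oblivious subspace embedding}, preprint (2026).

\bibitem{JS} K. Jogdeo and S.~M. Samuels, \emph{Monotone convergence of binomial probabilities and a generalization of Ramanujan's equation}, Ann. Math. Statist. \textbf{39} (1968), 1191--1195.

\bibitem{Kun} D. Kunisky, \emph{Generic MANOVA limit theorems for products of projections}, arXiv:2301.09543 (2023).

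\bibitem{MMP} M. Magsino, D.~G. Mixon and H. Parshall, \emph{Kesten--McKay law for random subensembles of Paley equiangular tight frames}, Constr. Approx. \textbf{53} (2021), 381--402.

\bibitem{RS} S. Ruetz and K. Schnass, \emph{Submatrices with nonuniformly selected random supports and insights into sparse approximation}, SIAM J. Matrix Anal. Appl. \textbf{42} (2021); arXiv:2012.02082.

\bibitem{Sch} K. Schnass, \emph{Conditioning of incoherent sub-dictionaries sampled from a coherent dictionary}, arXiv:2606.24323 (2026).

\bibitem{TrCRAS} J.~A. Tropp, \emph{Norms of random submatrices and sparse approximation}, C. R. Math. Acad. Sci. Paris \textbf{346} (2008), 1271--1274.

\bibitem{TrCond} J.~A. Tropp, \emph{On the conditioning of random subdictionaries}, Appl. Comput. Harmon. Anal. \textbf{25} (2008), 1--24.

\bibitem{TrPav} J.~A. Tropp, \emph{The random paving property for uniformly bounded matrices}, Studia Math. \textbf{185} (2008), 67--82.

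\end{thebibliography}

\end{document}
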